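# Unequal rates exclude coexistence in competing growth on $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two infections compete for $\mathbb R^d$, $d\ge2$, by means of spherical outbursts with random radii. The main result is that mutual unbounded growth has probability zero whenever the two infection rates differ. This settles a conjecture of Deijfen, Häggström and Bagley. The radii need only have a finite moment of order $d$, which is the condition under which the model is constructed. For equal rates, mutual unbounded growth is shown to be possible if some moment of order above $d+1$ is finite, and impossible if some moment of order below $d+1$ is infinite.

## 1 Introduction

Deijfen, Häggström and Bagley (2004) study a two-type version of the continuum growth model of Deijfen (2003). Assuming an exponential moment for the outburst radii, they rule out coexistence for all ratios of the infection rates outside an unspecified countable set. They conjecture that coexistence is possible exactly when the rates are equal. The present paper removes both the exceptional set and the exponential moment from their theorem.

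The model is as follows. At time zero, two disjoint bounded Borel sets $\Gamma_1,\Gamma_2\subset\mathbb R^d$ of positive volume are infected by type 1 and type 2 respectively. Outbursts occur in the type $i$ region at rate $\lambda_i>0$ per unit volume. An outburst passes its type to all uninfected points of a closed ball around the outburst point. The radii are i.i.d. with distribution $F$ on $(0,\infty)$. If
$$\int_0^\infty r^d\,dF(r)<\infty, \tag{1}$$
there are finitely many outbursts in each bounded time interval (Deijfen et al. 2004, Proposition 3.1). Let $G_i$ be the event that type $i$ eventually occupies an unbounded set, and put $G=G_1\cap G_2$.

**Theorem 1.1** *Let $d\ge2$ and assume (1). If $\lambda_1\ne\lambda_2$, then $P(G)=0$ for every choice of $\Gamma_1,\Gamma_2$.*

The corresponding conjecture for the Richardson model on $\mathbb Z^d$ is due to Häggström and Pemantle (1998), and Häggström and Pemantle (2000) excluded coexistence there for all but countably many ratios. Garet and Marchand (2008) showed that unequal types cannot both have positive density, and Ahlberg, Deijfen and Hoffman (2020) treated the half-plane. Recently Amir, Elboim and Kozma (2026) proved the conjecture on $\mathbb Z^2$. Their argument uses planarity, and they leave $d\ge3$ open. The proof of Theorem 1.1 works in every dimension, but it uses rotational invariance and does not settle the lattice problem.

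For equal rates, Deijfen and Häggström (2004) proved coexistence under an exponential moment; see also Gouéré (2007). Call $(\Gamma_1,\Gamma_2)$ *unblocked* if each type has positive probability of leaving the smallest origin-centred ball containing $\Gamma_1\cup\Gamma_2$. Carstens and Richthammer (2011, Theorem 1) proved that, for $d\ge2$ and under (1), $P(G)$ is positive either for all unblocked pairs or for none. The second result locates the moment threshold for equal rates.

**Theorem 1.2** *Let $d\ge2$ and $\lambda_1=\lambda_2$, and assume (1).*

*(a) If $\int r^\alpha dF(r)<\infty$ for some $\alpha>d+1$, then $P(G)>0$ for every unblocked pair.*

*(b) If $\int r^\alpha dF(r)=\infty$ for some $\alpha<d+1$, then $P(G)=0$.*

Thus "coexistence if and only if the rates are equal" holds under any moment of order above $d+1$, and the exponent $d+1$ cannot be lowered.

To prove Theorem 1.1, we measure the *lead* of the stronger type over a one-type process running at the weaker rate. At certain *exposed* points, a lead on a small scale suffices for the stronger type to escape and surround its opponent. A multiscale argument shows that a surviving stronger type cannot avoid these points, and a perturbation supplies the lead. Very heavy tails are treated separately, since single outbursts then decide the competition.

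Several ingredients come from earlier work. The comparison with the weaker process and the encircling spiral are from Häggström and Pemantle (2000) and Deijfen et al. (2004). Escape along a ray, and a perturbation that is small in total variation, are used in other forms by Amir et al. (2026). We also adapt the straightness argument of Newman (1995), the variance bound of Aldous (2016), and a renormalization of the kind used by Gouéré (2008).

Section 2 constructs the model and Section 3 collects auxiliary results. Section 4 disposes of very heavy tails. For the remaining distributions, Section 5 gives a local shape theorem and Section 6 the key proposition. The two theorems are proved in Sections 7 and 8.

## 2 Construction of the model

Write $\bar F=1-F$ and $\Gamma=\Gamma_1\cup\Gamma_2$, and let $B(x,r)$ denote a closed ball. After rescaling and relabelling, we may assume that $\lambda_1=1$, $\lambda_2=\lambda\ge1$ and $\bar F(1)\ge1/2$. We use a marked version of the construction in Deijfen and Häggström (2004) and Gouéré and Marchand (2008).

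Let $N$ be a Poisson process on $\mathbb R^d\times(0,\infty)^2$ with intensity $dx\,dF(r)\,d\sigma$. A point $\xi=(x_\xi,r_\xi,\sigma_\xi)$ of $N$ is called a *germ*, with centre $x_\xi$, radius $r_\xi$, delay $\sigma_\xi$ and ball $B_\xi=B(x_\xi,r_\xi)$. It is *small* if $r_\xi\le1$.

The germs carry i.i.d. marks $U_\xi$ with $E[1/U]=\lambda$. If $\lambda=1$, take $U\equiv\theta_0=1$. If $\lambda>1$, let $U$ have a density $g$ which is Lipschitz on $\mathbb R$ and positive exactly on an interval $(\theta_0,\theta)$ with $0<\theta_0<\theta<1$. A suitably placed narrow tent function will do. Replacing the delays by $\lambda U_\xi\sigma_\xi$ gives a copy of $N$.

Let $\tau(x)$ be the infection time of $x$. The germ $\xi$ bursts at time $\tau(x_\xi)+\sigma_\xi$ if $x_\xi$ has type 1, and at time $\tau(x_\xi)+U_\xi\sigma_\xi$ if $x_\xi$ has type 2. When a region becomes infected, the germs centred in it have not yet been examined. Its subsequent outbursts therefore form a fresh Poisson process of the correct rate, so this is the model of Section 1. Almost surely no two outbursts are simultaneous.

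A *chain* from $x_1$ to $x_{l+1}$ consists of distinct germs $\xi_1,\dots,\xi_l$ with centres $x_1,\dots,x_l$, such that $x_{i+1}\in B_{\xi_i}$ for each $i$. The points $x_1,\dots,x_{l+1}$ are its *vertices* and $\sum_i\sigma_{\xi_i}$ is its *duration*. Let $T(\Lambda,y)$ be the least duration of a chain from $\Lambda$ to $y$. The sets $\{y:T(\Lambda,y)\le v\}$, $v\ge0$, form the unit rate *one-type process* started from $\Lambda$. Put $\bar\tau=T(\Gamma,\cdot)$.

Both $u=\tau$ and $u=\bar\tau$ satisfy
$$u(y)\le u(x_\xi)+\sigma_\xi\qquad\text{for all }\xi\text{ and }y\in B_\xi. \tag{2}$$
Tracing back the outbursts responsible for infecting a point gives its *ancestral chain*, which starts in $\Gamma$. For a one-type process we call it a *geodesic*. Along an ancestral chain,
$$u(x_{i+1})\ge u(x_i)+\theta_0\sigma_{\xi_i},\qquad u\le u(x_{i+1})\text{ on }B_{\xi_i}. \tag{3}$$
By (2), $\tau\le\bar\tau$. Also, $\tau(y)$ is at least the sum of $U_\xi\sigma_\xi$ along the ancestral chain of $y$. So, from any state, the total infected set lies between one-type processes with rates $1$ and $\lambda$. We call $\bar\tau-\tau$ the *lead*.

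**Lemma 2.1** *Let $\lambda>1$. A point outside $\Gamma$ has type 2 if and only if its lead is positive. Moreover, if a chain starts at a type 2 point and*
$$\tau(x_1)+\sum_{i<j}U_{\xi_i}\sigma_{\xi_i}<\bar\tau(x_j)\qquad\text{for }2\le j\le l+1,$$
*then each $\tau(x_j)$ is at most the left-hand side.*

*Proof:* If $y$ has type 1, then $\tau(y)$ is the duration of its ancestral chain, so the lead is zero. Conversely, let $y\notin\Gamma$ have lead zero, and let $\xi$ be the last germ on the geodesic to $y$. In the two-type process, $\xi$ bursts no later than $\bar\tau(y)$, and strictly earlier if $x_\xi$ has type 2. Hence $x_\xi$ has type 1 and $\xi$ infects $y$. The last claim follows by induction on $j$. $\Box$

## 3 Preliminaries

Positive constants $c_d,C_d$ depend only on $d$. Positive constants $c,C$ may also depend on $F$, on the law of $U$, and on the numbers $M,K,L$ once these are fixed. All may change from line to line, and $\asymp$ means equality up to such constants.

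**Lemma 3.1** *Let $H$ be the first time at which a one-type process has a given increasing property. Then $EH\le v/P(H\le v)$ for $v>0$, and $P(H>2jEH)\le2^{-j}$ for integers $j\ge0$. Consequently the maximum of $n$ such variables, however dependent, has mean at most $C_d\log(2n)$ times the largest of their means.*

*Proof:* Monotonicity and the Markov property give $P(H>jv)\le P(H>v)^j$. $\Box$

Let $t(\rho,r)$ be the mean time for the one-type process from $B(0,\rho)$ to cover $B(0,r)$. Let $s(r)$ be the mean time for the process from $B(0,r)$ to leave $B(0,2r)$. Finally, put $a(r)=1/(r^d\bar F(r))\in(0,\infty]$.

**Lemma 3.2** *(a) If $r\ge2\rho$ and $n\ge1$, then $t(\rho,nr)\le C_d\,n\log(2n)\,t(\rho,r)$.*

*(b) $s(r)\le t(r,3r)\le C_d\,a(r)$.*

*Proof:* Enlarge a covered ball $B(0,R)$, $R\ge r$, to $B(0,R+r/4)$ repeatedly. For (a), the larger ball is covered by $C_d(R/r)^d$ balls $B(x,r)$ with $B(x,\rho)\subset B(0,R)$, and Lemma 3.1 applies. For (b), it suffices to have an outburst of radius above $r$ in each of $C_d$ suitably placed balls of radius $r/8$ inside $B(0,R)$. $\Box$

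In particular, $t(\rho,r)$ is always finite. Put $\mathbb L_\rho=d^{-1/2}\rho\,\mathbb Z^d$. The *site* of $x$ in $\mathbb L_\rho$ is a nearest lattice point; it lies within $\rho/2$ of $x$.

**Lemma 3.3** *There is $\varepsilon_d>0$ with the following property. Suppose each $z\in\mathbb L_\rho$ is open with probability at least $1-\varepsilon_d$, this event being determined by the germs centred in $B(z,100\rho)$. Let $n\ge C_d$. Outside an event of probability $C_de^{-c_dn}$, every sequence with steps at most $\rho$ that leads from $B(0,\rho)$ to $B(0,n\rho)^c$ contains at least $c_dn$ points with open sites and mutual distances above $300\rho$.*

*Proof:* Let $y_1$ be the first point, and let $y_{j+1}$ be the successor of the last point in $B(y_j,300\rho)$. This gives at least $l=\lfloor n/400\rfloor$ separated points, with $|y_{j+1}-y_j|\le301\rho$. There are at most $C_d^{\,l}$ possibilities for the first $l$ sites, and in each case their states are independent. The probability that half of them are closed in some case is at most $(2C_d\sqrt{\varepsilon_d})^l$. $\Box$

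**Lemma 3.4** *(a) With probability at least $1-C_de^{-c_dn}$, every chain with radii at most $\rho$, with one end in $B(0,\rho)$ and the other outside $B(0,n\rho)$, has duration above $c_d\,n\,s(\rho)$.*

*(b) For $n\ge C_d$ we have $s(nr)\ge c_d\min\{n\,s(r),\,n^{-d}a(r)\}$.*

*Proof:* (a) Call $z$ open if the process from $B(z,\rho)$ needs more than time $\varepsilon_ds(\rho)$ to leave $B(z,2\rho)$. By Lemma 3.1 we may apply Lemma 3.3 to the vertices, read in the appropriate order. After each selected vertex, with at most one exception, the chain leaves the corresponding ball $B(z,2\rho)$. These pieces of the chain are disjoint.

(b) Apply (a) with $\rho=r$ around $C_dn^d$ points forming an $r$-net of $B(0,nr)$. All these events hold with probability at least $3/4$. With probability at least $3/4$, no germ centred in $B(0,2nr)$ has radius above $r$ and delay below $c_dn^{-d}a(r)$. On the intersection, the crossing time satisfies the asserted bound. $\Box$

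An infected point need not be close to an infected unit ball. The next lemma controls this. Call a chain of $m+1$ small germs *thin* if there is no chain of at most the same duration that begins with the same germ, has all centres within distance $m$ of the first centre, and ends with a germ that is not small.

**Lemma 3.5** *The probability that a thin chain of $m+1$ germs and duration at most $v$ starts in a given set of volume $V$ is at most $Vv2^{-m}$.*

*Proof:* Suppose a thin chain begins with $\xi$ and has duration $\sigma_\xi+w$. The one-type process from $B_\xi$, built from the other germs, has at least $m$ outbursts by time $w$. Its first $m$ outbursts must be small, since otherwise the geodesic to the first larger one would contradict thinness. For fixed $\xi$ this has probability at most $2^{-m}$. Now apply the Mecke formula. $\Box$

Call a set *monochromatic* if all its points end up with the same type.

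**Lemma 3.6** *There is $M\ge10$ such that, almost surely on $G$, the annulus $\mathcal A(R)=\{R<|x|\le MR\}$ contains both types for all large $R$.*

*Proof:* Call a state *$R$-enclosing* if one type is contained in $B(0,R)$ and $\{R<|x|\le(M-2)R\}$ is fully infected.

Suppose that $\Gamma\subset B(0,R)$ and $\mathcal A(R)$ is monochromatic. The first outburst, if any, by which the other type leaves $B(0,R)$ must reach beyond $MR$. It thus covers $B(0,(M-2)R)$ while infecting nothing in $\mathcal A(R)$. Hence the process visits an $R$-enclosing state.

Now start from such a state and put $\ell_i=2^i(M-2)R$. Let stage $i$ last from the time when $\{R<|x|\le\ell_i\}$ is infected until the same holds for $\ell_{i+1}$. By Lemma 3.2, its mean length is at most $t(\ell_i/4,3\ell_i)\le C_d\,a(\ell_i/4)$. During this stage, the enclosed type first leaves $B(0,R)$ at rate at most $C_d\lambda R^d\bar F(\ell_i/4)$. So it ever leaves with probability at most $C_d\lambda\sum_i(R/\ell_i)^d$, which is below $1/2$ for large $M$.

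By Lévy's 0–1 law, the conditional probability of $G$ given the past tends to 1 on $G$. Thus, on $G$, enclosing states do not occur at arbitrarily late times. $\Box$

## 4 Crossing times and giant outbursts

Fix a large $K=K(d)$ and put
$$R_k=K^k,\qquad s_k=s(R_k),\qquad q_k=s_k/a(R_k).$$
Roughly, $q_k$ is the chance of an outburst of radius $R_k$ while the infection crosses that scale. For $r\ge2$, write $t(r)=t(1,r)$. We first show that covering takes no longer than crossing, up to a constant.

**Proposition 4.1** *For $k\ge1$ we have $t(R_{k-1},10R_k)\le Cs_k$ and $s_{k+1}\asymp s_k$. If $q_k\to0$, then $t(r)\asymp s_k$ for $R_k\le r\le R_{k+1}$, and*
$$c\,(r'/r)^{1/2}\le t(r')/t(r)\le C\,(r'/r)^2\qquad\text{for }r'\ge r\ge2. \tag{4}$$

*Proof:* Lemmas 3.2(b) and 3.4(b) give $s_{k+1}\ge cs_k$. Call $j$ a *reset* if $j=0$ or $s_{j+1}<\sqrt K s_j$. For large $K$, Lemma 3.4(b) shows that a reset $j\ge1$ satisfies $a(R_j)\le Cs_j$. Hence $t(R_j,3R_j)\le Cs_j$ at every reset.

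Fix a reset $j$, and put $\rho=R_j$ and $t_k=t(\rho,10R_k)$. By Lemma 3.2(a), $t_{j+1}\le Cs_{j+1}$. We claim that, if $k>j$ and there is no reset in $(j,k]$, then
$$t_{k+1}\le C_d(\log K)\,t_k+Cs_{k+1}. \tag{5}$$

For $|y|\le R_{k+1}$, let $H_y$ be the time at which the process from $B(0,R_k)$ first contains a ball of radius $\rho$ centred in $B(y,R_k)$. We show that $EH_y\le Cs_{k+1}$.

The process from a union of sets is the union of the processes from these sets. Covering $B(0,R_{k+1})$ by $C_dK^d$ balls of radius $R_k$, we see that the process from $B(0,R_k)$ leaves $B(0,R_{k+1})$ by time $2s_{k+1}$ with probability at least $c_dK^{-d}$. The infected set is connected and its law is rotation invariant. It therefore meets $B(y,R_k)$ by that time with probability at least $c_dK^{-2d}$.

Put $n=C_1s_{k+1}/s_j$, where $C_1$ is a large constant, so that $n\ge cC_1K^{(k-j)/2}$. By Lemma 3.4(a), outside an event of probability $C_dK^{d(k-j)}e^{-c_dn}$, every chain into $B(y,R_k)$ with radii at most $\rho$ and duration at most $2s_{k+1}$ starts within $n\rho$ of that ball. Choose $C_1$ so that this error is at most half the preceding lower bound, whatever the value of $k-j\ge1$.

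Apply this to the longest final piece with radii at most $\rho$ of a geodesic into $B(y,R_k)$. That piece starts in an infected ball of radius $\rho$. So with probability at least $c$, at time $2s_{k+1}$ there is such a ball centred within $(n+1)\rho$ of $B(y,R_k)$. Moving it into position takes mean time at most $Cn\,t(\rho,3\rho)\le Cs_{k+1}$. Lemma 3.1 now gives $EH_y\le Cs_{k+1}$.

To obtain (5), first cover $B(0,R_k)$. Then restart and wait for all $H_y$ with $y$ in an $R_k$-net of $B(0,R_{k+1})$. Then let each of the resulting $C_dK^d$ balls cover the concentric ball of radius $10R_k$, which takes mean time at most $C_d(\log K)t_k$. Now $B(0,R_{k+1})$ is covered, and Lemma 3.2(a) gives (5).

For large $K$, (5) implies $t_{k+1}/s_{k+1}\le\frac12t_k/s_k+C$. Hence $t(R_j,10R_k)\le Cs_k$ whenever $j$ is the last reset before $k$. This proves the first assertion, and then $s_{k+1}\le t(R_{k-1},3R_{k+1})\le Cs_k$.

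If $q_k\to0$, there is a last reset. Then $s_{k+1}\ge\sqrt Ks_k$ eventually, and $t(R_{k+1})\le Cs_k$. Since also $t(R_k)\ge s_{k-1}$, the remaining assertions follow, the upper bound in (4) being Lemma 3.2(a). $\Box$

**Proposition 4.2** *If $\limsup q_k>0$, then $P(G)=0$ for every $\lambda\ge1$.*

*Proof:* Let $\zeta_k$ be the first time the total infected set contains a ball of radius $R_k$, and let $\mathcal F_k$ be the history up to that time. For large $k$, let $D_k$ be the supremum of $|x|$ over points infected strictly before $\zeta_k$, and put $Y_k=D_k/R_k$.

If $\zeta_{k+1}=\zeta_k$, then $D_{k+1}=D_k$. Otherwise, all outbursts in $[\zeta_k,\zeta_{k+1})$ have radius below $R_{k+1}$. By Proposition 4.1 and Lemma 3.1, $(\zeta_{k+1}-\zeta_k)/s_{k+1}$ has a uniformly exponential tail given $\mathcal F_k$. Restart the construction at $\zeta_k$ and apply Lemma 3.4(a) to the delays $\lambda U_\xi\sigma_\xi$. This gives
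$$P\big(D_{k+1}>D_k+(n+1)R_{k+1}\mid\mathcal F_k\big)\le C(1+Y_k)^de^{-cn}.$$
It follows that
$$E[Y_{k+1}\mid\mathcal F_k]\le Y_k/K+C\log(2+Y_k)\le Y_k/2+C.$$
So there is a fixed integer $b$, with $K^b\ge2(M+1)$, such that for each large $k_0$ we have $P(D_k\le R_{k+b}\mid\mathcal F_{k_0})\ge1/2$ for all sufficiently large $k$.

Suppose that $D_k\le R_{k+b}$. If the outburst at $\zeta_k$ has radius at least $(M+1)R_{k+b}$, then $\mathcal A(R_{k+b})$ is monochromatic. If not, the infected set lies in $B(0,R_{k+2b})$, and it needs mean time at least $s_{k+2b}/\lambda$ to leave $B(0,2R_{k+2b})$. During this period, outbursts of radius above $R_{k+3b}$ occur at rate at least $cR_k^d\bar F(R_{k+3b})$. Such an outburst ends the period and makes $\mathcal A(2R_{k+2b})$ monochromatic. Its probability equals the expected integrated rate, which is at least $cq_{k+3b}$.

Hence, for each $R$, the event that $\mathcal A(R')$ is monochromatic for some $R'\ge R$ has conditional probability at least $c\limsup q_k$ given any $\mathcal F_{k_0}$. By Lévy's 0–1 law it has probability one, and Lemma 3.6 finishes the proof. $\Box$

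## 5 A local shape theorem

In Sections 5–7 we assume that $q_k\to0$. By Proposition 4.1, the function
$$q(r)=r^d\,t(r)\,\bar F(r),\qquad r\ge2,$$
is bounded and tends to zero. Also, for $r\ge K$, the process from $B(0,1)$ needs mean time at least $ct(r)$ to leave $B(0,r)$.

The growth may be superlinear, so we let the time constant depend on the scale. Given $r,\eta,\mu$, put $m=\lceil\sqrt r\rceil$ and call a point $z$ *regular* if the following hold.

- **(R1)** Every germ centred in $B(z,100r)$ with delay at most $\mu r/\eta$ has radius at most $\eta r$.
- **(R2)** Every chain from a point $x\in B(z,20r)$ to a point $y$ has duration at least $\mu(\min\{|x-y|,80r\}-\eta r)$.
- **(R3)** For all $x,y\in B(z,9r)$, some chain from $B(x,1)$ to $y$ has duration at most $\mu(|x-y|+\eta r)$.
- **(R4)** No thin chain of $m+1$ germs and duration at most $\mu r$ starts in $B(z,10r)$.

It suffices to check (R2) for chains with vertices in $B(x,80r)$, since other chains can be cut at the boundary of that ball. Given (R2), and for small $\eta$, the chains in (R3) stay in $B(z,30r)$. So regularity is determined by the germs centred in $B(z,100r)$. It does not involve the marks.

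**Proposition 5.1** *There are $A\ge10$ and $\eta_*>0$ with the following property. Call $(r,\eta)$ admissible if*
$$\eta\le\eta_*,\qquad r\ge\eta^{-2A},\qquad q\le\eta^A\text{ on }[\eta^Ar,r].$$
*For every admissible pair there is $\mu\asymp t(r)/r$ such that any given point is regular with probability at least $1-\eta$.*

*Proof:* Take $z=0$. Write $T(x,y)=T(B(x,1),y)$ and
$$\bar t=t(r),\qquad\varepsilon=\eta^{24d+6},\qquad\rho=\varepsilon^2r,\qquad\ell=\eta^{12}r.$$
Let $\mathcal E$ be the event that no germ centred in $B(0,2\varepsilon^{-4}r)$ has radius above $\rho$ and delay at most $\bar t/\varepsilon$, and that no thin chain of $m+1$ germs and duration at most $\bar t/\varepsilon$ starts in this ball. If $A$ is large and $\eta_*$ small, then $3m\le\rho$, and by (4) and Lemma 3.5,
$$P(\mathcal E^c)\le C\varepsilon^{-6d-5}q(\rho)+C\varepsilon^{-4d-1}r^{d+2}2^{-m}\le\varepsilon.$$
On $\mathcal E$, whenever $|y|\le\varepsilon^{-4}r$ and $T(x,y)\le\bar t/\varepsilon$,
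$$T(x,\cdot)\le T(x,y)\text{ on some unit ball centred within }\rho\text{ of }y. \tag{6}$$
To see this, look at the last $m+1$ germs of the geodesic. If one is not small, use the last such germ. If the geodesic consists of at most $m$ germs, all small, use $B(x,1)$. Otherwise use the fact that these $m+1$ germs do not form a thin chain.

*Variance.* Let $H=T(0,y)$ with $|y|\le1000r$, so that $EH\le C\bar t$. Let $(S_v)$ be the process from $B(0,1)$ and put $\psi(\Lambda)=ET(\Lambda,y)$. Then $\min\{v,H\}+\psi(S_v)$ is a square integrable martingale of finite variation with terminal value $H$. Its jumps $-\Delta_i$ satisfy $\Delta_i\ge0$ and $\sum\Delta_i=EH$. Therefore
$$\operatorname{Var}H=E\sum\Delta_i^2\le EH\cdot E\max_i\Delta_i.$$
With probability at least $1-C\varepsilon$, the event $\mathcal E$ occurs, $H\le\bar t/\varepsilon$, and $S_{\bar t/\varepsilon}\subset B(0,\varepsilon^{-4}r)$. For the last event, use Lemma 3.1 and $t(\varepsilon^{-4}r)\ge c\varepsilon^{-2}\bar t$. In that case, by (6), each outburst up to time $H$ lies in a ball of radius $2\rho$ concentric with a previously infected unit ball. It thus lowers $\psi$ by at most $t(2\rho)\le C\varepsilon\bar t$. Since always $\Delta_i\le EH$, we get $\operatorname{Var}H\le C\varepsilon\bar t^{\,2}$.

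*Uniformity.* Let $Z$ be the supremum of $T(x,y)$ over $|x|\le600r$ and $|x-y|\le3\ell$. If $z_j$ is the site of $x$ in $\mathbb L_{2^j}$, then $B(z_{-1},1/2)\subset B(x,1)$ and $B(z_{j+1},2^{j+1})\subset B(z_j,2^{j+2})$. Apply Lemma 3.1 at each scale to the times needed to cover $B(z_j,2^{j+2})$ from $B(z_j,2^j)$. With (4), this gives
$$EZ\le C\sum_{1/2\le2^j\le2\ell}t(2^{j+2})\log(r/2^j)\le C\eta^4\bar t.$$

Put $f(v)=ET(0,ve)$, where $e$ is a unit vector. Moving the initial ball shows that $|f(v)-f(v')|\le t(2+|v-v'|)$. An $\ell$-net of $B(0,500r)$ has at most $C\eta^{-24d}$ pairs. By the inequalities of Chebyshev and Markov, with probability at least $1-C\eta^2$ we have $\mathcal E$, $Z\le\eta^2\bar t$, and $|T(x,y)-f(|x-y|)|\le\eta^2\bar t$ for all these pairs. Work on this event. By (6), moving both arguments of $T$ to nearby net points changes it by at most $2Z$. Hence
$$\big|T(x,y)-f(|x-y|)\big|\le C\eta^2\bar t\qquad\text{for all }x,y\in B(0,500r). \tag{7}$$

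*Linearity.* The infected set is connected, so (7) gives $f(v')\ge f(v)-C\eta^2\bar t$ for $v\le v'\le500r$. Let $v,w\ge0$ with $v+w\le100r$, and put $y=(v+w)e$. By (6),
$$T(0,y)\le T(0,ve)+Z+T(ve,y).$$
On the other hand, the geodesic to $y$ has a vertex $x$ with $\big||x|-v\big|\le\rho$. Then $|x-y|\ge w-\rho$ and $T(0,y)\ge T(0,x)+T(x,y)$. Together with (7), this gives
$$|f(v+w)-f(v)-f(w)|\le\kappa:=C\eta^2\bar t.$$

Let $\mu=f(100r)/(100r)\asymp\bar t/r$ and $\tilde f(v)=f(v)-\mu v$, and let $\omega$ be the supremum of $|\tilde f|$ on $[0,50r]$. Taking $v+w=100r$ shows that $|\tilde f|\le\omega+\kappa$ on $[0,100r]$. Taking $v=w$ then gives $2\omega\le\omega+2\kappa$. So $|\tilde f|\le3\kappa$ on $[0,100r]$. For small $\eta_*$, (7) now gives (R2) and (R3), while $\mathcal E$ gives (R1) and (R4). $\Box$

We take $\eta_*$ small enough for the next lemma as well.

**Lemma 5.1** *Let $(r,\eta)$ be admissible, let $B(0,1)\subset\Gamma\subset B(0,\sqrt r)$, and suppose that (R3) and (R4) hold at $z$. Let $u\in\{\tau,\bar\tau\}$ and $x,y\in B(z,8r)$. If $u(x)-\inf_{B(x,r)}u\le r^{1/4}t(r)$, then*
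$$u(y)\le u(x)+\mu(|x-y|+5\eta r).$$

*Proof:* By (2) and (R3), it suffices to find a unit ball centred within $3\eta r$ of $x$ on which $u\le u(x)+\eta\mu r$. Put $l=\lceil r^{1/3}\rceil$ and consider the last $l(m+1)\le\eta r$ germs of the ancestral chain of $x$. If one is not small, use the last such germ and (3). If the chain is shorter and all its germs are small, use $B(0,1)$.

Otherwise, split these germs into $l$ blocks of length $m+1$. By (3), some block has duration at most $\theta_0^{-1}r^{-1/12}t(r)\le\eta\mu r$. This block is not thin, so (2) gives the required ball. $\Box$

## 6 A key proposition

Let $\lambda>1$ and $B(0,1)\subset\Gamma$. Fix $\theta<\theta_1<\theta_2<1$ with $\theta_2\ge1/2$, and put
$$\lambda_*=E\frac1{U-\theta_0},\qquad\beta=\frac1{6\lambda_*},\qquad L=10^4M\exp\frac{\pi}{\sqrt{1-\theta_2^2}}.$$
Here $1<\lambda_*<\infty$, since $g$ is Lipschitz. Let $\delta>0$ be a sufficiently small constant. The constants $C$ in this section do not depend on $\delta$.

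A *ladder* of height $n\ge1$ is a sequence of admissible pairs $(r_k,\eta_k)$, $0\le k\le n$, such that
$$r_k=L^kr_0,\qquad\sum_k\sqrt{\eta_k}\le\delta,\qquad\Gamma\subset B(0,\sqrt{r_0}).$$
Let $\mu_k$ be the corresponding numbers from Proposition 5.1.

A *tower* is a sequence of sites $z_k\in\mathbb L_{r_k}$, each regular at its own level, with $z_n=0$ and $|z_{k-1}-z_k|\le r_k$. A point $x$ is *exposed* if $2r_{n-1}\le|x|\le2000r_{n-1}$ and $|x-z_0|\le2r_0$ for some tower. Then $|x-z_k|\le2r_k$ for all $k$. The set of exposed points does not depend on the marks.

**Proposition 6.1** *If an exposed point has lead at least $\beta\mu_0r_0$, then all of $\mathcal A(r_n/M)$ has type 2.*

The proof is deterministic and rests on two lemmas. If the origin is regular at level $n$, then (R2) and (R3) give
$$\big|\bar\tau(y)-\mu_n|y|\big|\le2\eta_n\mu_nr_n\qquad\text{for }|y|\le8r_n, \tag{8}$$
and geodesics from $\Gamma$ to points of $B(0,r_n)$ stay in $B(0,2r_n)$.

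**Lemma 6.1** *Suppose that $z_n,\dots,z_j$ satisfy the requirements on a tower, and let $u\in\{\tau,\bar\tau\}$.*

*(a) For $x,y\in B(z_j,8r_j)$ we have $|u(x)-u(y)|\le\mu_j(|x-y|+5\eta_jr_j)$.*

*(b) Consider an ancestral chain for $u$ with vertices in $B(0,8r_n)$. Every step with an end in $B(z_j,7r_j)$ has delay at most $\mu_jr_j/\eta_j$ and length at most $\eta_jr_j$.*

*Proof:* Use downward induction on $j$. Part (a) follows from Lemma 5.1. Its hypothesis holds for $j=n$ by (8), and for $j<n$ by (a) at level $j+1$ together with (4).

In (b), both ends of the step lie in $B(z_j,8r_j)$. For $j=n$ this is assumed, and for $j<n$ the step has length at most $\eta_{j+1}r_{j+1}\le r_j$. By (a) and (3), its delay is at most $17\mu_jr_j/\theta_0\le\mu_jr_j/\eta_j$. Now apply (R1). $\Box$

The next lemma says that, seen from an exposed point, $\bar\tau$ grows at nearly full rate in the outward direction on all scales above $r_0$.

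**Lemma 6.2** *Let $x$ be exposed, and put $e=x/|x|$ and $\mu=\mu_n$. Then $|\mu_j/\mu-1|\le C\delta$ for all $j$, and*
$$\bar\tau(x+ve)-\bar\tau(x)\ge\mu v-C\delta\mu(v+r_0)\qquad\text{for }0\le v\le|x|.$$

*Proof:* Consider chains from $B(z_j,1)$ to a point at distance $r_j$ from $z_j$. Comparing (R3) at either of the levels $j,j+1$ with (R2) at the other gives $|\mu_j/\mu_{j+1}-1|\le C(\eta_j+\eta_{j+1})$. This proves the first claim.

Put $y=x+ve$ and let $k$ be the least index with $v\le r_k$. Then $|y|\le r_n$, and $y\in B(z_j,3r_j)$ for $j\ge k$. Follow the geodesic backwards from $y$. Let $w$ be the first vertex at distance at least $v$ from $y$. For $k\le j<n$, let $w_j$ be the first vertex at distance at least $r_j$. Let $w_n\in\Gamma$ be the initial vertex. By Lemma 6.1(b), $|y-w|\le v+\eta_kr_k$ and $|y-w_j|\le2r_j$. Put $e_j=(y-w_j)/|y-w_j|$.

If $w'$ is a vertex between $w_j$ and $y$, then (R2) and Lemma 6.1(a) give
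$$|w_j-w'|+|w'-y|\le|w_j-y|+7\eta_jr_j.$$
By the law of cosines,
$$\big|(y-w')-|y-w'|\,e_j\big|\le C\sqrt{\eta_j}\,r_j. \tag{9}$$
Taking $w'=w_{j-1}$ gives $|e_{j-1}-e_j|\le C\sqrt{\eta_j}$ for $k<j\le n$. Since $|e_n-e|\le C\delta$, it follows that $|e_k-e|\le C\delta$. Taking $j=k$ and $w'=w$ in (9) now gives $|w-x|\le C\delta r_k$. Therefore
$$\bar\tau(y)\ge\bar\tau(w)+\mu_k(v-\eta_kr_k)\ge\bar\tau(x)+\mu_k(v-C\delta r_k).$$
Finally, $r_k\le Lv+r_0$. $\Box$

*Proof of Proposition 6.1:* Let $x$ be the exposed point, put $\mu=\mu_n$, and fix $y\in\mathcal A(r_n/M)$. Let $\gamma$ be the unit speed curve that runs radially from $x$ to $2x$ and then follows a planar logarithmic spiral to $y$, turning through an angle of at most $\pi$. This is where $d\ge2$ is used. By the choice of $L$, $|\gamma(v)|$ increases at rate at least $\theta_2$. So $\gamma$ stays in $B(0,r_n)$ and has length at most $2r_n$. Using Lemma 6.2 for $v\le|x|$ and (8) for $v\ge|x|$, we get
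$$\bar\tau(\gamma(v))\ge\bar\tau(x)+\theta_2\mu v-C\delta\mu(v+r_0). \tag{10}$$

Put $b=\min\{\beta,\theta_2-\theta_1\}/40$, and define $v_0=0$, $\ell_i=b(v_i+r_0)$ and $v_{i+1}=v_i+\ell_i$. We show by induction that, as long as $\gamma(v_i)$ is defined,
$$\tau(\gamma(v_i))\le\tau(x)+\theta_1\mu v_i. \tag{11}$$

This is trivial for $i=0$. If it holds for $i$, then (10) and the assumed lead at $x$ show that the lead at $\gamma(v_i)$ is at least $10\mu\ell_i$. Let $j$ be the least index with $r_j\ge v_i+r_0$, or $j=n$ if there is none. Then $\gamma(v_i)\in B(z_j,3r_j)$ and $cr_j\le\ell_i\le r_j/10$. Lemma 6.1(a), applied to both $\tau$ and $\bar\tau$, shows that the lead is positive throughout $B(\gamma(v_i),3\ell_i)$. By Lemma 2.1, this whole ball has type 2.

By (R3), some chain from $B(\gamma(v_i),1)$ to $\gamma(v_{i+1})$ has duration at most $\mu_j(\ell_i+\eta_jr_j)$. By (R2), its vertices lie in that type 2 ball. So each of its germs bursts after at most $\theta$ times its delay. Using Lemma 6.1(a) for the first vertex, we obtain
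$$\tau(\gamma(v_{i+1}))\le\tau(\gamma(v_i))+(\theta+C\delta)\mu\ell_i.$$
This proves (11) for $i+1$. The last of the type 2 balls contains $y$. $\Box$

It remains to see that type 2 cannot avoid the exposed points.

**Lemma 6.3** *The following holds for all sufficiently small $\varepsilon$, uniformly over ladders. Suppose that each $z\in\mathbb L_{r_k}$, $0\le k\le n$, is declared nice with probability at least $1-\varepsilon$, according to the marked germs centred in $B(z,100r_k)$, and that nice sites are regular at their level. Then, outside an event of probability $2\varepsilon$, if $\mathcal A(r_n/M)$ contains a type 2 point, there exist*

- *a tower of nice sites,*
- *a type 2 ancestral chain in $B(0,8r_n)$ that ends outside $B(0,r_n/M)$, and*
- *a vertex $x$ of this chain with $|x-z_0|\le r_0/2$ and $500r_{n-1}\le|x|\le1500r_{n-1}$.*

*Proof:* A site of level 0 is *good* if it is nice. A site $z$ of level $k\ge1$ is *good* if it is nice and any two sites of level $k-1$ in $B(z,r_k)$ that are not good lie within $300r_{k-1}$ of each other. Goodness is determined within $B(z,100r_k)$. If $p_k$ is the supremum of the failure probabilities at level $k$, independence gives $p_k\le\varepsilon+Cp_{k-1}^2$. Hence $p_k\le2\varepsilon$ for all $k$.

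Suppose that $z_n=0$ is good. Take the ancestral chain of a type 2 point in $\mathcal A(r_n/M)$, and stop it at its first vertex outside $B(0,r_n/M)$. By (3) and (8), its delays are at most $2\mu_nr_n/\theta_0$. By (R1), its steps are at most $\eta_nr_n\le r_{n-1}$. Let $y_n$ be its first vertex with $|y_n|\ge1000r_{n-1}$.

Suppose we have found good sites $z_n,\dots,z_k$ and a vertex $y_k\in B(z_k,r_k/2)$. Consider $y_k$ and the first later vertex at distance at least $302r_{k-1}$ from it. By Lemma 6.1(b), that distance is at most $303r_{k-1}$. The sites of these two vertices in $\mathbb L_{r_{k-1}}$ lie in $B(z_k,r_k)$ and are more than $300r_{k-1}$ apart, so one of them is good. Call it $z_{k-1}$, and call the corresponding vertex $y_{k-1}$.

The total displacement is at most $303\sum_{k<n}r_k\le400r_{n-1}$. Since $r_n/M\ge10^4r_{n-1}$, the later vertices needed above always exist. Take $x=y_0$. $\Box$

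## 7 Proof of Theorem 1.1

Let $\lambda>1$. By Proposition 4.2 we may assume that $q_k\to0$. By restarting when $B(0,1)$ is fully infected, we may also assume that $B(0,1)\subset\Gamma$. We have to produce a lead at an exposed point, and the method depends on how fast $q$ decays.

### Case 1: $q(r)\le r^{-c_0}$ for some $c_0\in(0,1)$ and all large $r$

Fix a small $\varepsilon>0$, and put $r_k=L^kr_0$ and $\eta_k=r_k^{-c_0/(2A)}$. If $r_0$ is large, this gives a ladder of every height $n$, with all $\eta_k\le\varepsilon/3$.

At levels $k\ge1$, let nice mean regular. A site $z$ of level 0 is nice if it is regular and

1. every chain from $B(z,r_0/2)$ to $B(z,r_0)^c$ has $\sum_i(U_{\xi_i}-\theta_0)\sigma_{\xi_i}\ge2\beta\mu_0r_0$;
2. at most $J$ germs centred in $B(z,r_0)$ have delay at most $\mu_0r_0/\eta_0$, and all of them have marks at least $\theta_0+2/J$.

The delays $\lambda_*(U_\xi-\theta_0)\sigma_\xi$ define a copy of $N$. By (R2) for this copy, condition 1 fails with probability at most $\eta_0$. Choose $J$ so large that condition 2 fails with probability at most $\varepsilon/3$. Let $\Omega$ be the event that the conclusion of Lemma 6.3 holds for infinitely many $n$. Then $P(\Omega)\ge1-2\varepsilon$.

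By Lemma 3.6, almost surely on $G\cap\Omega$ the tower, chain and vertex $x$ of Lemma 6.3 exist for infinitely many $n$. Follow the chain from $x_1=x$ to its first later vertex $x_{l+1}$ outside $B(z_0,r_0)$. By Lemma 6.1(b), $x_{l+1}$ is exposed and condition 2 applies to the germs used. In particular $l\le J$.

Put $\theta_*=\theta_0+1/J$. Each of these germs has $U_\xi-\theta_*\ge(U_\xi-\theta_0)/2$. Since $\tau\le\bar\tau$, condition 1 gives
$$\bar\tau(x_j)-\tau(x_1)-\theta_*\sum_{i<j}\sigma_{\xi_i}\ \begin{cases}>0,&2\le j\le l,\\ \ge\beta\mu_0r_0,&j=l+1.\end{cases} \tag{12}$$

Let $\mathcal G_\nu$ be generated by all of $N$, without marks, together with the marks of the germs whose centres are infected before the $\nu$th outburst. The first $\nu$ outbursts, the function $\bar\tau$ and the exposed points are $\mathcal G_\nu$-measurable. Given $\mathcal G_\nu$, the remaining marks are i.i.d. with density $g$.

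Fix $n_0$. Let $\mathcal C_\nu\in\mathcal G_\nu$ be the event that there is a chain of at most $J$ germs such that

- none of its centres is infected before the $\nu$th outburst, and that outburst gives type 2 to the first centre;
- it ends at the centre of a germ, and this point is exposed for some height $n\ge n_0$;
- (12) holds.

We have shown that $\mathcal C_\nu$ occurs infinitely often, almost surely on $G\cap\Omega$. On $\mathcal C_\nu$, choose such a chain measurably. With conditional probability at least $P(U\le\theta_*)^J>0$, all its marks are at most $\theta_*$. In that case Lemma 2.1, (12) and Proposition 6.1 show that $\mathcal A(r_n/M)$ is monochromatic.

By Lévy's 0–1 law, almost surely on $G\cap\Omega$ some $\mathcal A(r_n/M)$ with $n\ge n_0$ is monochromatic. Since $n_0$ is arbitrary, Lemma 3.6 gives $P(G\cap\Omega)=0$. Thus $P(G)\le2\varepsilon$, and so $P(G)=0$.

### Case 2: no such $c_0$ exists

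Now ladders of unbounded height need not exist over a fixed $r_0$. We instead find a scale whose outbursts are rare but used by all long geodesics, and delay these outbursts for type 1 only.

*Choice of scales.* Put $b=8d+8$ and $c_0=1/(4b+4)$. Then $\limsup r^{c_0}q(r)=\infty$. For large $Q$, choose $\rho\ge2$ at which $q(r)\min\{r,Q\}^{c_0}$ is at least half its supremum, and put $p=q(\rho)$. As $Q\to\infty$ the supremum diverges. Hence $\rho\to\infty$, $p\to0$, and eventually $\rho\ge p^{-4b-4}$. Below, $o(1)$ refers to this limit. For $r\ge p^{b+1}\rho$,
$$q(r)\le2p\max\{1,\rho/r\}^{c_0}\le2p^{3/4}\le\sqrt p.$$

Take scales $r_k=L^kr_0$, one of which, say $r_j$, equals $\rho$, such that
$$p^b\rho\le r_0<Lp^b\rho,\qquad p^{-2}\rho\le r_n<Lp^{-2}\rho.$$
Put $\eta_k=\eta=p^{1/(2A)}$. These pairs are admissible and $n\le C\log(1/p)$, so they form a ladder for large $Q$. Put $h=\mu_0r_0$ and $V=2\mu_nr_n$. By (4),
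$$h\le Cp^{b/2}t(\rho),\qquad V\le Cp^{-4}t(\rho)\le\rho^{1/4}t(\rho). \tag{13}$$

*Large outbursts save time.* Let $N_\rho$ consist of the germs with radius at most $\rho$, and let $\bar\tau_\rho\ge\bar\tau$ be the corresponding passage time from $\Gamma$. We claim that, with probability $1-o(1)$,
$$\min_{B(z,\rho)}\bar\tau\le\min_{B(z,\rho)}\bar\tau_\rho-cp^{-1}t(\rho) \tag{14}$$
for every $z\in\mathbb L_\rho$ with $r_{n-1}\le|z|\le r_n$ and $\min_{B(z,\rho)}\bar\tau_\rho\le V$.

Call a site of $\mathbb L_\rho$ open if it is regular at level $j$ for $N_\rho$. By (R1), a site that is regular for $N$ is open. Conversely, at an open site (R3) and (R4) hold for both $N_\rho$ and $N$. Condition on $N_\rho$, and for each $z$ as above choose an $N_\rho$-geodesic to a point attaining the minimum. By Lemma 3.3, outside an event of probability $o(1)$, each of these geodesics has at least $cp^{-2}$ vertices with open sites, at mutual distances above $300\rho$ and at distance above $\rho$ from its endpoint.

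Let $x'$ be such a vertex. Along the geodesic we have $\bar\tau\le\bar\tau_\rho\le V$. By (13), Lemma 5.1 therefore applies at the vertices in $B(x',\rho)$, both to $\bar\tau$ and, in the environment $N_\rho$, to $\bar\tau_\rho$. Steps from these vertices have delay at most $2\mu_j\rho$, and hence length at most $\eta\rho$. So the first later vertex $x''$ with $|x''-x'|\ge0.8\rho$ lies in $B(x',0.9\rho)$, and (R2) gives
$$\bar\tau_\rho(x'')-\bar\tau_\rho(x')\ge(0.8-\eta)\mu_j\rho.$$

Call $x'$ a *success* if some germ centred in $B(x',0.1\rho)$ has radius above $\rho$ and delay at most $0.1\mu_j\rho$. The ball of such a germ contains $x''$, so
$$\bar\tau(x'')-\bar\tau(x')\le(0.2+5\eta)\mu_j\rho.$$
By (2), $\bar\tau_\rho-\bar\tau$ is nondecreasing along the geodesic, and each success increases it by at least $\mu_j\rho/2$. Given $N_\rho$, the successes on one geodesic are independent, each with probability at least $cp$. So there are at least $c/p$ of them, except with probability $e^{-c/p}$. A union bound over the at most $Cp^{-2d}$ sites $z$ proves (14).

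*The perturbation.* Define a marked process $N'$ as follows. For every germ centred in $B(0,2r_n)$ with $r_\xi>\rho$ and $U_\xi\sigma_\xi\le V$, add $h$ to the delay and adjust the mark so that $U_\xi\sigma_\xi$ is unchanged.

In the coordinates $\sigma$ and $w=U\sigma$, the original intensity has density $w^{-1}\varphi(\sigma/w)$, where $\varphi(v)=g(1/v)/v$ is Lipschitz with compact support in $(0,\infty)$. For fixed $w$, a shift of $\sigma$ by $h$ changes this density by at most $C\min\{1,h/w\}$ in $L^1(d\sigma)$. The total variation distance between two Poisson laws is at most the $L^1$ distance between their intensities. By (13), this is at most
$$Cr_n^d\bar F(\rho)\int_0^V\min\{1,h/w\}\,dw\le Cp^{1-2d}\,\frac{\sqrt{hV}}{t(\rho)}\le Cp. \tag{15}$$
In particular, with probability $1-o(1)$, $N'$ has all the almost sure properties used above, such as marks in $(\theta_0,\theta)$ and no simultaneous outbursts. Primes will denote objects built from $N'$.

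*Conclusion.* Call a site nice if it is regular for both $N$ and $N'$. This fails with probability at most $2\eta+Cp=o(1)$. Discard the exceptional events above and that of Lemma 6.3.

Suppose that $\mathcal A(r_n/M)$ contains a type 2 point in the original process, and let $x$ be the vertex from Lemma 6.3. It is exposed for $N'$. Since $\bar\tau'\ge\bar\tau$ and the products $U_\xi\sigma_\xi$ are unchanged, Lemma 2.1 applies in $N'$ to the original ancestral chain of $x$. This gives $\tau'(x)\le\tau(x)\le\bar\tau(x)$.

We next check that $\bar\tau'(x)\ge\bar\tau(x)+h$. The $N'$-geodesic to $x$ stays in $B(0,2r_n)$ and has duration at most $V$. If it uses a germ of radius above $\rho$, that germ has been delayed, and the claim follows. Otherwise $\bar\tau_\rho(x)\le\bar\tau'(x)\le V$. Then (14) for the site of $x$ in $\mathbb L_\rho$, together with Lemma 6.1(a) at level $j$, gives
$$\bar\tau(x)\le\bar\tau'(x)-(cp^{-1}-C)\,t(\rho)\le\bar\tau'(x)-h.$$

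So in the perturbed process $x$ has lead at least $h\ge\beta\mu_0r_0$. By Proposition 6.1, all of $\mathcal A(r_n/M)$ has type 2 in that process. With (15), we conclude that in the original process
$$P\big(\mathcal A(r_n/M)\text{ contains a type 2 point}\big)\le P\big(\text{all of }\mathcal A(r_n/M)\text{ has type 2}\big)+o(1).$$
Thus this annulus contains both types with probability $o(1)$. Since $r_n\to\infty$, Lemma 3.6 and Fatou's lemma give $P(G)=0$. $\Box$

## 8 Proof of Theorem 1.2

*(a)* By Lemma 3.2(a), $s_k\le t(3R_k)\le CR_k\log R_k$ for $k\ge1$. The moment assumption therefore gives $q_k\to0$, and $q(r)\le r^{-c_0}$ for some $c_0\in(0,1)$ and all large $r$. Put $r_k=2^kr_0$ and $\eta_k=r_k^{-c_0/(2A)}$, with $\mu_k$ from Proposition 5.1. If $r_0$ is large, then $\sum_k\sqrt{\eta_k}$ is as small as we wish, and with probability above $1/2$ the origin is regular at every level. Work on this event.

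Let $e$ be a unit vector, $\Gamma_1=B(0,1)$ and $\Gamma_2=B(r_0e,1)$. For $n\ge1$, consider the geodesic from $\Gamma_1$ to $w_n=r_ne$. For $j<n$, let $w_j$ be its first vertex outside $B(0,r_j)$. Downward induction gives $|w_j|\le(1+\eta_j)r_j$. Indeed, the delays before $w_j$ are at most $T(\Gamma_1,w_{j+1})\le2\mu_{j+1}r_{j+1}\le\mu_jr_j/\eta_j$, so (R1) applies.

By (R2) and (R3),
$$|w_{j-1}|+|w_j-w_{j-1}|\le|w_j|+4\eta_jr_j.$$
As in (9), the directions of $w_{j-1}$ and $w_j$ differ by at most $C\sqrt{\eta_j}$. Hence $|w_0-r_0e|\le r_0/4$ if $r_0$ is large. Then (R2) and (R3) give $T(\Gamma_2,w_0)<T(\Gamma_1,w_0)$, and consequently $T(\Gamma_2,w_n)<T(\Gamma_1,w_n)$. With equal rates, this forces $w_n$ to have type 2.

Thus $P(G_2)>1/2$. By symmetry $P(G_1)>1/2$, and so $P(G)>0$. The theorem of Carstens and Richthammer stated in Section 1 extends this to all unblocked pairs.

*(b)* Suppose that $P(G)>0$. Then $q_k\to0$ by Proposition 4.2. For each fixed $i\ge1$, Lemma 3.4(b) gives $s_{k+i}\ge c_dK^is_k$ for all large $k$. Since $i$ is arbitrary, $s_k\ge R_k^{1-o(1)}$. It follows that
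$$\bar F(R_k)=q_kR_k^{-d}/s_k\le R_k^{-d-1+o(1)},$$
so all moments of order below $d+1$ are finite. $\Box$
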